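\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{restated}{Theorem \ref{main}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{A $\frac56$-Approximation Algorithm for Maximum TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time $\frac56$-approximation algorithm for the symmetric maximum traveling salesman problem with arbitrary non-negative weights. The best previous factor was $\frac45$. We replace certain triangles and squares of a maximum cycle cover by gadgets, compute a second cover, and expand the gadgets without losing weight. The resulting multigraph is split into three sets of disjoint paths. For this step we prove that, with a single exception, every connected multigraph of maximum degree at most five and arboricity at most three has linear arboricity at most three.
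\end{abstract}

\section{Introduction}

\subsection{Motivation and Related Work}

An instance of the maximum traveling salesman problem (Max TSP) is a complete undirected graph on $n$ vertices with non-negative edge weights $w$. The goal is a Hamiltonian cycle of maximum weight, and we write $\OPT$ for that weight. The triangle inequality is not assumed. The problem is APX-hard, already for weights one and two \cite{PY}.

Most algorithms for Max TSP begin with a maximum-weight cycle cover, or $2$-factor. Its weight is at least $\OPT$, but every cycle must give up an edge, which is expensive when the cycle is short. Deleting the lightest edge of each cycle gives the factor $\frac23$ of Fisher, Nemhauser and Wolsey \cite{FNW}. Serdyukov \cite{S} reached $\frac34$ by adding a maximum matching and splitting the union into two sets of paths. Hassin and Rubinstein \cite{HR} obtained $\frac{25}{33}-\varepsilon$ with a randomized algorithm, and Paluch, Mucha and M\k{a}dry \cite{PMM} obtained $\frac79$. To our knowledge, the best factor before this paper is the $\frac45$ of Dudycz, Marcinkowski, Paluch and Rybicki \cite{DMPR}. Metric weights allow better factors, such as $\frac78$ \cite{KM}.

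The paper \cite{DMPR} is the closest to ours. It shows that two copies of a cycle cover together with a matching split into three sets of paths, unless they contain certain triangles or squares called \emph{kites}. This gives $\frac56$ on instances without kites. To handle kites, it computes a second, relaxed cover using ``half-edge'' gadgets and splits a larger multigraph into five sets of paths. We show that kites need not cost anything.

\begin{theorem}\label{main}
There is a deterministic polynomial-time algorithm that, given a complete undirected graph with non-negative edge weights, computes a Hamiltonian cycle of weight at least $\frac56\OPT$.
\end{theorem}

\begin{corollary}\label{cover}
In any graph with non-negative edge weights, a set of vertex-disjoint paths with at least $\frac56$ of the maximum possible weight can be computed in polynomial time.
\end{corollary}

Splitting a graph into sets of paths is also a classical topic in graph theory. A \emph{linear forest} is a union of vertex-disjoint paths. Akiyama, Exoo and Harary \cite{AEH} conjectured that a simple graph of maximum degree $\Delta$ splits into $\lceil(\Delta+1)/2\rceil$ linear forests; see \cite{CDG} for recent progress. Enomoto and P\'eroche \cite{EP} proved the case $\Delta=5$. We need this case for multigraphs, where there are obstructions, and we determine all of them.

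Our multigraphs have no loops, and two parallel edges form a cycle. Let $m(U)$ be the number of edges with both ends in $U$. Call a multigraph \emph{sparse} if its maximum degree is at most $5$ and $m(U)\le3(|U|-1)$ for every nonempty vertex set $U$. A \emph{path coloring} is a coloring of the edges with three colors in which every color class is a linear forest. Let $K^*$ be $K_{3,3}$ with the edges of one perfect matching tripled.

\begin{theorem}\label{color}
Every sparse multigraph with no component isomorphic to $K^*$ has a path coloring, and one can be found in polynomial time.
\end{theorem}

\subsection{Overview}

The following observation links path colorings to tours.

\begin{prop}\label{link}
Let $G$ be a multigraph made of copies of edges of the instance. A path coloring of $G$ yields a linear forest, and hence a tour, of weight at least $\frac13w(G)$.
\end{prop}

Indeed, we take the heaviest color class and join its paths by arbitrary edges. Our algorithm, THREEPATHS, builds a path-colorable multigraph of weight at least $\frac52\OPT$.

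The design follows the method that Karp and Ravi \cite{KR} used for Graphic TSP in cubic bipartite graphs. They replace configurations containing short cycles by gadgets, solve the problem in the modified graph, and expand. Their gadgets are chosen so that \emph{every} solution of the modified graph expands at a controlled cost. We use this method both to compute the multigraph and to color it, and in our case the cost is zero.

Other ingredients also have earlier sources. Kites, and the use of matching gadgets to make a second cover avoid short cycles of the first, come from \cite{PMM,DMPR}. Removing one linear forest and then splitting a graph of maximum degree $4$ into two is the approach of \cite{EP} for simple graphs. The path exchanges in Section~\ref{first} are variants of P\'osa's rotations \cite{P}.

\section{A $\frac56$-Approximation Algorithm for Max TSP}

\subsection{Overview}

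Until Section~\ref{finish} we assume that $n$ is even and $n\ge6$. Let $C$ be a maximum-weight cycle cover, with all cycles of length at least $3$, and let $M$ be a maximum-weight perfect matching. An optimal tour is a cycle cover and is the union of two perfect matchings, so
\begin{equation}\label{CM}
w(C)+w(M)\ge\tfrac32\OPT .
\end{equation}
We will add a $2$-regular multigraph $D$. The sum $C+M+D$ is $5$-regular, so only sets of at most four vertices can prevent it from being sparse.

\begin{definition}
A \emph{$3$-kite} is a triangle of $C$ that contains an edge of $M$. A \emph{$4$-kite} is a $4$-cycle of $C$ whose vertices are matched among themselves by $M$.
\end{definition}

Our gadgets force $D$ to leave every kite. They allow $D$ to use an edge inside a kite twice, so $C+M+D$ may have edges of multiplicity $4$. We repair these by local exchanges. One of the exchanges creates a vertex of degree $6$, which we hide in a further gadget before applying Theorem~\ref{color}.

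\subsection{Gadgets}\label{gadgets}

We build an auxiliary graph by deleting the edges inside each kite and inserting gadgets. A \emph{factor} of this graph is a subgraph in which every original vertex has degree $2$ and every new vertex has degree $1$.

\begin{definition}
Let $X$ be the vertex set of a kite and let $\varphi,\psi:X\to\mathbb R\cup\{-\infty\}$. The \emph{selector} for $(\varphi,\psi)$ has new vertices $h,h'$, and new vertices $x',x''$ for each $x\in X$. Its edges $hh'$, $xx'$ and $x'x''$ have weight $0$. Its edges $x''h$ and $x''h'$ have weights $\varphi(x)$ and $\psi(x)$. Edges of weight $-\infty$ are omitted.
\end{definition}

If a factor uses $hh'$, it uses no edge $xx'$ of the selector. Otherwise it uses exactly two such edges $xx'$ and $yy'$, with $x\ne y$. We then say that the selector \emph{selects} the edge $xy$. The best way to do so earns the \emph{price}
\[
\max\{\varphi(x)+\psi(y),\ \varphi(y)+\psi(x)\}.
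\]
The \emph{star selector} at $x$ has $\varphi(x)=0$ and $\psi(y)=w(xy)$ for $y\ne x$, with all other values $-\infty$. It selects at most one edge at $x$, and the price of that edge is its weight.

\paragraph{The gadget for a $3$-kite.} Let the triangle be $abc$, with $ab\in M$. We insert the star selectors at $a$ and at $c$.

\paragraph{The gadget for a $4$-kite.} Name the vertices so that $ab,cd\in M$, $w(ab)\ge w(cd)$, and
\[
w(ab)+w(cd)\ \ge\ W:=w(bc)+w(da)\ \ge\ w(ac)+w(bd).
\]
The first inequality holds because $M$ is optimal. We may assume that the cycle of $C$ is $abcda$, since no other $4$-cycle on these vertices is heavier. Put
\[
t(cd)=\min\{w(cd),W/2\},\qquad t(ab)=W-t(cd).
\]
Then $t(cd)\le w(cd)$ and $t(ab)\le w(ab)$. We insert the star selectors at $a$ and at $c$, together with the following \emph{cross selector}.

\begin{prop}
There is a selector that prices $ab$ at $t(ab)$, prices $cd$ at $t(cd)$, and prices each of the other four edges at its weight.
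\end{prop}
\begin{proof}
Since $t(ab)+t(cd)=W$, the equations
\[
\varphi(a)+\varphi(b)=t(ab),\quad \varphi(b)+\varphi(c)=w(bc),\quad
\varphi(c)+\varphi(d)=t(cd),\quad \varphi(d)+\varphi(a)=w(da)
\]
have a solution. By adding a constant at $a,c$ and subtracting it at $b,d$, we arrange that $\varphi(a)+\varphi(c)=w(ac)$. Then
\[
\delta:=\varphi(b)+\varphi(d)-w(bd)=W-w(ac)-w(bd)\ge0 .
\]
Let $\psi=\varphi$ on $\{a,c\}$ and $\psi=\varphi-\delta$ on $\{b,d\}$. The price of $bd$ is $w(bd)$, and the price of every other edge $xy$ is $\varphi(x)+\varphi(y)$.
\end{proof}

\subsection{The Algorithm}

\begin{algorithm}[H]
\caption{THREEPATHS}
\begin{flushleft}\ttfamily
Input: a weighted complete graph of even order $n\ge6$\\
Compute $C$ and $M$\\
$D\leftarrow$ SECONDCOVER($C,M$)\\
$G\leftarrow$ REPAIR($C+M+D$)\\
$G'\leftarrow$ COMPRESS($G$)\\
Find a path coloring of $G'$ and expand it to $G$\\
Return the heaviest color class, completed to a tour
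\end{flushleft}
\end{algorithm}

\subsubsection{Finding the second cover}

SECONDCOVER computes a maximum-weight factor of the auxiliary graph. This is a weighted matching problem and takes polynomial time \cite{Sch}. The multigraph $D$ consists of the original edges in the factor, together with one copy of an edge for each selector that selects it. Thus $D$ is $2$-regular. We write $\pi(D)$ for the weight of the factor. It differs from $w(D)$ only in that a copy of $ab$ or $cd$ chosen by a cross selector is counted at its value $t$.

\subsubsection{Repairing overfull edges}

An edge is \emph{overfull} if it has multiplicity $4$ in $C+M+D$. Such an edge lies in $M$ and is selected twice. It is therefore an $M$-edge of a $4$-kite, selected by a star selector and by the cross selector. Each kite has at most one overfull edge.

We rename the kite so that its cycle is still $abcda$, the overfull edge is $ab$, and $w(bc)\ge w(da)$. We no longer require $w(ab)\ge w(cd)$. The multigraph $D$ has no other edges at $a$ or $b$. Let $j\in\{0,1\}$ be the multiplicity of $cd$ in $D$. REPAIR applies one of two exchanges.
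\begin{itemize}
\item[(R1)] If $t(ab)>W/2$, replace one copy each of $ab$ and $cd$ by one copy each of $bc$ and $da$.
\item[(R2)] If $t(ab)\le W/2$, replace one copy of $ab$ by a copy of $bc$. We call the kite \emph{skewed}.
\end{itemize}
In a skewed kite, the edges $ab,bc,cd,da$ have multiplicities $3,2,2+j,1$. Each of $c$ and $d$ has $2-j$ further edges, which belong to $D$ and leave the kite. We call these its \emph{outer} edges.

\subsubsection{Compressing skewed kites}

In each skewed kite, COMPRESS deletes $a$ and $b$ and gives $cd$ multiplicity $3$. If $j=1$, it also moves the end of the outer edge at $d$ to $c$. It then treats two kinds of components separately.

A \emph{twin} component consists of two compressed kites $\{c,d\}$ and $\{c',d'\}$, both with $j=0$, joined by the edges $cc',cd',dc',dd'$. Twin components are set aside and colored during expansion.

In a component isomorphic to $K^*$, the six single edges form a $6$-cycle. We replace them by two copies of the heavier perfect matching of this cycle, and we make the same replacement in $G$. None of these edges was moved, since a compressed kite with $j=1$ has a vertex of degree $3$. The component becomes a hexagon with multiplicities $3,2,3,2,3,2$.

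We call the resulting multigraph $G'$.

\section{Accounting for Short Cycles}

\subsection{Expanding selectors}

\begin{lemma}\label{weight}
The auxiliary graph has a factor, and $w(G)\ge\frac52\OPT$.
\end{lemma}
\begin{proof}
Since $n\ge6$, the edges of an optimal tour inside any kite form a forest. We assign these edges to distinct selectors that price them at their weights. In a $3$-kite, the two selectors offer $\{ab,ac\}$ and $\{ac,bc\}$, so any two edges can be assigned.

In a $4$-kite, use the names of Section~\ref{gadgets}. Number the star at $a$, the star at $c$ and the cross selector $1,2,3$. The available selectors are:
\[
\begin{array}{c|cccccc}
\text{edge}&ab&cd&bd&da&bc&ac\\\hline
\text{selectors}&1&2&3&1,3&2,3&1,2,3
\end{array}
\]
Among sets of at most three edges, only the triangles $abd$ and $bcd$ violate Hall's condition. So the assignment exists, and $\pi(D)\ge\OPT$.

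Give each copy of an edge in $C+M+D$ a value: its price if it was selected, and its weight otherwise. No value exceeds the corresponding weight, and by \eqref{CM} the values sum to at least $\frac52\OPT$. In each exchange we remove the copy of $ab$ that has value $t(ab)$. In (R1), the definition of $t$ gives $t(ab)=W-w(cd)$, so we remove value $W$ and add value $W$. In (R2), we remove at most $W/2$ and add $w(bc)\ge W/2$. The replacement in a copy of $K^*$ does not decrease the weight.
\end{proof}

\begin{lemma}\label{sparse}
The multigraph $G'$ is sparse and has no component isomorphic to $K^*$.
\end{lemma}
\begin{proof}
Consider the multigraph just after the skewed kites are compressed. Its degrees are at most $5$ and its multiplicities are at most $3$. It contains a cover by the cycles of $C$, in which each compressed kite is a cycle of length $2$.

We have $\lfloor5k/2\rfloor\le3(k-1)$ for $k\ge5$. So a set $U$ violating sparsity has either $3$ vertices and $7$ edges, or $4$ vertices and $10$ edges. At most one edge leaves $U$, and hence $U$ is a union of cycles of the cover.

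Count the edges of $C$, $M$ and $D$ in this order. A $3$-kite spans at most $3+1+2$ edges, and any other triangle of $C$ spans at most $3+0+3$. A $4$-kite spans at most $4+2+3$ edges, a number that (R1) preserves. Any other $4$-cycle of $C$ spans at most $4+1+4$. So $U$ consists of two compressed kites joined by four edges. Outer edges occur only once in $D$, so $U$ is a twin component.

Twin components are removed, and the hexagons that replace copies of $K^*$ are sparse.
\end{proof}

\subsection{Expanding skewed kites}

\begin{lemma}\label{expand}
Every path coloring of $G'$ can be expanded to a path coloring of $G$.
\end{lemma}
\begin{proof}
A triple edge uses all three colors, so two further edges at the same end have different colors. We expand the kites one at a time. Outer edges keep their colors, and $ab$ receives all three colors.

Suppose $j=0$. Number the colors so that the outer edges at $c$ have colors $1$ and $2$. Give $cd$ colors $1,3$, give $bc$ colors $2,3$, and give $da$ color $2$. In color $1$ we have added an isolated edge. In color $2$ we have subdivided $cd$. In color $3$ we have extended a path that ended at $c$. So all three classes remain linear forests.

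Suppose $j=1$. Both outer edges were at $c$ in $G'$, so their colors differ. Let the one at $c$ have color $1$. Give color $1$ to the path $badc$, and give each other color to a copy of the path $abcd$. Each outer edge meets an end of the path of its color. No color has two outer edges, so no cycle arises.

Finally, consider a twin component. Give $cc'$ and $dd'$ color $1$, give $cd'$ color $2$, and give $dc'$ color $3$. Color the second kite by the rule for $j=0$. In the first kite, use the path $cba$ for color $1$, the path $cdab$ for color $2$, and the path $dcba$ for color $3$. No vertex meets three edges of one color. Only color $1$ has two edges between the kites, and it does not connect $c$ to $d$ inside the first kite.
\end{proof}

\subsection{Choosing the first linear forest}\label{first}

It remains to prove Theorem~\ref{color}. We will choose one color class so that the next lemma supplies the other two.

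A \emph{system} is a multigraph together with \emph{stubs}, which are edges with only one end. Some disjoint pairs of stubs are \emph{tied}. Degrees count both edges and stubs, and a vertex of degree $4$ is \emph{heavy}. A $2$-coloring of the edges and stubs is \emph{good} if no vertex meets a color three times, tied stubs have different colors, and no cycle is monochromatic.

\begin{lemma}\label{two}
Suppose a system has maximum degree at most $4$, multiplicities at most $2$, no two adjacent heavy vertices, and no triangle with two double sides. Then it has a good coloring.
\end{lemma}

The proof is in Appendix A. Now let $G$ be any connected sparse multigraph with at least three vertices. Let $U$ be inclusion-minimal among the sets of at least three vertices that have at most three leaving edges. Possibly $U=V(G)$. The leaving edges are called \emph{ports}. If there are ports, suppose that one or two of them are marked \emph{red}, and that two red ports share an end in $U$ only if three ports share that end.

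Form $G_U$ from $G[U]$ by adding the red ports, each ending at its own new vertex of degree $1$, called a \emph{tip}. A spanning linear forest $F$ of $G_U$ is \emph{admissible} if it contains the red ports and a copy of every triple edge. These edges of $F$ are \emph{forced}. Let $H_F$ be the system $G[U]-E(F)$, with the remaining ports as stubs.

\begin{lemma}\label{forest}
At least one of the following holds.
\begin{itemize}
\item[(i)] For some admissible $F$, the system $H_F$ has maximum degree at most $4$ and no two adjacent heavy vertices.
\item[(ii)] $G$ is $5$-regular and has a Hamiltonian cycle containing a copy of every triple edge.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof, degrees of vertices of $U$ are taken in $G$. An admissible forest exists, because the triple edges are disjoint and a vertex with two red ports has no triple edge.

Call a path \emph{bad} in either of two cases: it is a single vertex of degree at least $4$; or it has at least two vertices, all of degree $5$, and its ends are joined by an edge not on the path. We call this edge the \emph{closing edge}. A bad path contains no tip. It can be rerouted to start at any of its vertices while keeping its forced edges: add the closing edge, and delete an unforced edge at that vertex.

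Call an admissible forest \emph{optimal} if it has the fewest components and, subject to this, the fewest bad components. In an optimal forest, ends of different components are not adjacent.

Suppose an optimal $F$ has no bad component. If a component has two ends of degree $5$ joined by an edge outside $F$, then it contains a vertex of smaller degree, and we reroute it to start there. The heavy vertices of $H_F$ are the path ends of degree $5$, and now (i) holds.

So assume that an optimal $F$ has a bad component $D_0$. If $D_0$ spans $U$, there is no red port, hence no port at all, and (ii) holds. We assume that $D_0$ does not span $U$ and derive a contradiction.

\medskip\noindent\emph{Exchanges.}
The \emph{sides} of an edge $f$ of a path $P$ are the two components of $P-f$. Consider any optimal forest, a bad component $Z$, another component $P$, and a vertex $y\in P$ adjacent to $Z$.
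\begin{itemize}
\item[(E1)] No path starting at $y$ spans $V(P)$ and contains its forced edges. In particular, $y$ is not an end of $P$.
\item[(E2)] Let $f$ be an unforced edge of $P$ with sides $A\ni y$ and $B$. If $y$ is an end of $f$, or if $A$ is bad, then $B$ is bad.
\item[(E3)] Let $f$ and $g$ be distinct unforced edges of $P$, with $f$ to the left of $g$. If the right side of $f$ and the left side of $g$ are bad, then $y$ is neither the left end of $f$ nor the right end of $g$.
\end{itemize}
If (E1) failed, we could merge $Z$ and $P$. For (E2), delete $f$ and join $Z$ to $A$ at $y$, rerouting as needed. The number of components is unchanged. The joined path is not bad, since otherwise it could be merged with $B$ through $f$. So $B$ is bad, and the new forest is again optimal. For (E3), delete $f$ and $g$ and add the two closing edges. This gives a path spanning $V(P)$ from the left end of $f$ to the right end of $g$, and (E1) applies.

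\medskip\noindent\emph{Growing a list of bad paths.}
We grow a list $D_0,D_1,\dots$ of disjoint bad paths, called \emph{members}. For $i\ge1$, the member $D_i$ is a side of an unforced edge of $F$. The other end of that edge is the \emph{hook} of $D_i$. The hook lies in no member, and it is adjacent to an earlier member, which we fix as the \emph{parent} of $D_i$. Some members that consist of two vertices joined by a triple edge will be declared \emph{stumps}. The \emph{inner} vertex of a stump is the one next to its hook.

An \emph{arrow} is an edge of $G[U]$ that leaves a member, directed away from it, except that no arrow starts at the inner vertex of a stump. Heads of arrows are \emph{targets}. We maintain the following invariant:
\begin{equation}\label{inv}
\text{the only targets inside members are inner vertices of stumps.}
\end{equation}
It is enough to check that a new member contains no existing target, apart from its inner vertex if it is a stump. Indeed, a new arrow violating \eqref{inv} would be the reverse of an existing arrow. The inner vertex of a stump receives at most one arrow.

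Each member $D_i$ is a component of an optimal forest $F(D_i)$, defined as follows. Put $F(D_0)=F$. If $X$ is the parent of $D_i$, start from $F(X)$, detach $D_i$ from its hook, and join $X$ to that hook as in (E2).

Let $P\ne D_0$ be a component of $F$, and call $P$ minus its members the \emph{core} of $P$. In each $F(D_i)$, the component containing this core is $P$, except that each member of $P$ may have been replaced by its parent. Every target is adjacent to the component $D_i$ of some $F(D_i)$, so (E1)--(E3) apply to targets in the core. In particular, an end of $P$ lying in the core is not a target.

Give each stump \emph{quota} $2$, and each other member quota $4$. Call $P$ \emph{balanced} if the number of arrows it receives is at most the sum of the quotas of its members plus the number of its red ports. We show that a member can be added whenever some $P$ is not balanced.

Call a target \emph{stiff} if both of its edges in $F$ are forced. It has either a red port and a triple edge, or two red ports and a third port. So it receives at most as many arrows as it has red ports. It is next to a tip, so it lies in no bad side of an unforced edge. We may therefore ignore stiff targets in the three cases below.

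\medskip\noindent\emph{Case 1: $P$ has no member.}
If $P$ has no target, it is balanced. Otherwise let $y$ and $y'$ be its leftmost and rightmost targets. If the edge to the left of $y$ is unforced, its left side is bad by (E2) and can be added. The same holds to the right of $y'$. So suppose that both of these edges are forced.

Then $y\ne y'$, and the edge $f$ to the right of $y$ and the edge $g$ to the left of $y'$ are unforced. By (E2), the right side of $f$ and the left side of $g$ are bad. By (E3), $f=g$. The five edges at $y'$ are now a triple edge, $f$, and an arrow. So the closing edge of the right side is a copy of the triple edge, and that side has two vertices. The same holds for the left side. We add the right side as a stump with hook $y$.

This four-vertex path stays balanced from now on. Its two middle vertices receive one arrow each, and its ends receive none. We never add a second member to it, and we exclude it below.

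\medskip\noindent\emph{Case 2: $P$ has one member.}
Let the member be $A$, at the left end, with hook $z$ and parent $X$. It was added in Case 1, so $z$ is a target. Let $y$ be the rightmost target. If the edge to the right of $y$ is unforced, its right side can be added by (E2). Suppose that this edge is forced. If $y=z$, then $z$ receives at most four arrows, and $P$ is balanced.

Otherwise let $g$ be the edge to the left of $y$, which is unforced. By (E2), its left side is bad in some $F(D_i)$, with either $A$ or $X$ attached at $z$. The same path occurs in $F(X)$ or in $F(A)$, respectively, and both $X$ and $A$ are adjacent to $z$. Applying (E2) there shows that the right side of $g$ is bad. As in Case 1, this side consists of two vertices joined by a triple edge. The left end of $g$ is adjacent to $A$ or $X$ through the closing edge of the left side. So we can add the right side as a stump.

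\medskip\noindent\emph{Case 3: $P$ has two members.}
We show that $P$ is balanced. Let $A$ be the earlier member, at the left end, with hook $z$ and parent $X$. Let $R$ be the later member, with hook $z'$ and parent $\bar R$. Only $R$ can be a stump. If $z=z'$, then $P$ receives at most $5+1$ arrows and is balanced. Assume $z\ne z'$.

Write $\{A,X\}=\{L,\bar L\}$, where $L$ is the one attached at $z$ in $F(\bar R)$. The paths attached to the core are as follows:
\[
\begin{array}{c|cccc}
\text{forest}&F(\bar L)&F(L)&F(\bar R)&F(R)\\\hline
\text{attached at }(z,z')&(L,R)&(\bar L,R)&(L,R)&(L,\bar R)
\end{array}
\]
Both $L$ and $\bar L$ are adjacent to $z$, and both $R$ and $\bar R$ are adjacent to $z'$.

Call an edge $f$ of the core \emph{active} if it is unforced and one of its ends is a target. By (E2), one side of an active edge is bad in some $F(D_i)$. If its left side is bad with $L$ or $\bar L$, then (E2) in $F(\bar L)$ or $F(L)$ shows that its right side is bad with $R$. If its right side is bad with $R$ or $\bar R$, then (E2) in $F(\bar R)$ or $F(R)$ shows that its left side is bad with $L$. Hence \emph{both sides of every active edge are bad when $(L,R)$ is attached}.

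Suppose that $f$ and $g$ are active, with $f$ to the left of $g$. The closing edge of the left side of $g$ joins $L$ to a vertex on the right side of $f$. By (E2) in $F(L)$, the left side of $f$ is bad with $\bar L$. So $\bar L$ is adjacent to the left end of $f$, contrary to (E3) in $F(\bar L)$. Thus at most one edge is active.

If $R$ is a stump, then no edge is active. To see this, use the edge $g$ and the forest $F(D_i)$ from Case 2. There the left side of $g$ is bad and the right end of $g$ is adjacent to $D_i$. An active edge would contradict (E3).

The path $P$ has no tip, so every inactive core edge at a target is triple. If no edge is active, the only possible targets in the core are $z$ and $z'$, and $P$ receives at most $2+2+1$ arrows. If $f$ is active, let $x$ be its left end. If $x=z$, the left side of $f$ receives at most four arrows. Otherwise it receives at most two at $z$, at most one at $x$, and no others. The right side is symmetric, and the total quota is $8$. So $P$ is balanced.

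\medskip\noindent\emph{Counting.}
The list cannot grow forever, so eventually every $P\ne D_0$ is balanced. At least four edges of $G$ leave each member. For one or two vertices this follows from the degrees, and for more it follows from the minimality of $U$. Two edges leave a stump at its non-inner vertex. No red port meets a member. Hence the number of arrows is at least the total quota minus the number of non-red ports.

On the other hand, no arrow enters $D_0$. So the number of arrows is at most the total quota, minus $4$, plus the number of red ports. There are therefore at least four ports, a contradiction.
\end{proof}

\subsection{Coloring sparse multigraphs}

The next lemma covers outcome (ii). Its proof is in Appendix B. A side of a triangle is \emph{multiple} if its multiplicity is at least $2$.

\begin{lemma}\label{ham}
Let $G\ne K^*$ be a sparse $5$-regular multigraph in which no triangle has two multiple sides. If some Hamiltonian cycle contains a copy of every triple edge, then $G$ has a path coloring.
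\end{lemma}

\begin{proof}[Proof of Theorem~\ref{color}]
We use induction on the number of vertices. We may assume that $G$ is connected and has at least three vertices. Every smaller multigraph below is connected and has a vertex of degree at most $4$, so it is not $K^*$.

We use two gadgets for a set with at most three leaving edges. One is a single vertex. The other is a triple edge, each end of which receives at most two of the leaving edges. Both preserve sparsity, because they can be built by adding vertices one at a time with at most three edges each.

\emph{Bridges.} If $G$ has a bridge, color its two sides by induction. Each end of the bridge meets some color at most once. Permute the colors on one side so that these two colors agree, and give that color to the bridge. Assume from now on that there is no bridge.

\emph{A triangle with three double sides.} Each of its vertices has at most one leaving edge. Contract the triangle and color by induction. No color appears on three leaving edges. So we can assign the three colors bijectively to the three vertices, with no vertex assigned the color of its leaving edge. Give each color to the two-edge path centered at its vertex. This is a path coloring.

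\emph{A triangle $vuu'$ with $vu,vu'$ multiple, $uu'$ single, and $v$ of degree $5$.} Besides two copies each of $vu$ and $vu'$, the vertex $v$ has a fifth edge $vx$, where possibly $x\in\{u,u'\}$. Delete $v$ and make $uu'$ a triple edge. If the result is sparse, color it by induction and choose a color that $x$ meets at most once. Give that color to $vx$ and to the original edge $uu'$. Route the other two colors along $uvu'$.

If the result is not sparse, some set $Y\ni u,u'$ with $v\notin Y$ has $m(Y)\ge3|Y|-4$ in $G$. In particular $|Y|\ge3$. For $X=Y\cup\{v\}$, sparsity of $G$ gives $m(X)=3(|X|-1)$ and $x\notin X$. At most $5|X|-2m(X)=6-|X|$ edges leave $X$, and $vx$ is not a bridge. So $X=\{v,u,u',s\}$, where $su$ and $su'$ are double, and one edge leaves $X$ at each of $v$ and $s$.

Contract $X$ and color by induction. The edges inside $X$ split into the paths $vusu'$, $vu'us$ and $uvu's$. If the two leaving edges have the same color, give it to the second path. Otherwise give the color at $v$ to the first path and the color at $s$ to the third. The remaining paths receive the remaining colors.

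\emph{The general case.} Now no vertex of degree $5$ lies on two multiple sides of a triangle. Choose $U$ as in Section~\ref{first}. If $U\ne V(G)$, replace $U$ by a gadget and color by induction. If exactly two ports share an end in $U$, we use the triple edge, with those two ports at one end. Otherwise we use the single vertex. Mark as red the ports whose color is most frequent, choosing one color in case of a tie, and call it color $1$. This marking meets the assumptions of Section~\ref{first}, and the non-red ports have distinct colors.

Apply Lemma~\ref{forest}. In outcome (ii), Lemma~\ref{ham} finishes the proof. In outcome (i), give $F$ color $1$, and tie the stubs of $H_F$ if there are two. Multiplicities in $H_F$ are at most $2$. The heavy vertices in the construction of $F$ have degree $5$ in $G$, so no triangle of $H_F$ has two double sides. By Lemma~\ref{two}, $H_F$ has a good coloring with colors $2$ and $3$. After swapping these colors if necessary, it agrees with the colors of the ports.

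A monochromatic cycle in the combined coloring would have to use two ports. Both gadgets are connected in every color, so the part of the cycle outside $U$ would give a monochromatic cycle in the smaller multigraph. Hence we have a path coloring of $G$.

\emph{Running time.} Each reduction makes one smaller instance, or splits the vertex set. The set $U$ can be found by enumerating cuts of at most three edges. In Lemma~\ref{forest}, start from any admissible forest and carry out the proof. Whenever a conclusion drawn from optimality fails, the exchange that proves it gives a better forest. This can happen only $O(|U|^2)$ times. The appendices use only local reductions and polynomially many choices.
\end{proof}

\begin{remark}
Among multigraphs of maximum degree at most $5$, both hypotheses of Theorem~\ref{color} are necessary. This is clear for sparsity. In a path coloring of $K^*$, each color would be a Hamiltonian path containing all three triple edges. Its two single edges would lie in the same perfect matching of the $6$-cycle of single edges. This is impossible, as each of these matchings has three edges. The exception corresponds to the complete digraph on three vertices, a known exception for directed linear arboricity \cite{HLBS}.
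\end{remark}

\subsection{Main Theorem}\label{finish}

\begin{restated}
There is a deterministic polynomial-time algorithm that, given a complete undirected graph with non-negative edge weights, computes a Hamiltonian cycle of weight at least $\frac56\OPT$.
\end{restated}
\begin{proof}
Instances with $n\le5$ are solved by enumeration. Let $n\ge6$ be even. By Lemma~\ref{sparse} and Theorem~\ref{color}, we can find a path coloring of $G'$, and Lemma~\ref{expand} expands it to $G$. By Lemma~\ref{weight} and Proposition~\ref{link}, its heaviest class is a linear forest of weight at least $\frac13\cdot\frac52\OPT$.

Let $n\ge7$ be odd, and fix a vertex $z$. For each pair $u,v$ of other vertices, delete $z$, change the weight of $uv$ to $w(uz)+w(zv)$, and compute a linear forest as above. If the forest contains $uv$, replace that edge by the path $uzv$. This gives a linear forest of the same weight in the original instance. When $u$ and $v$ are the neighbors of $z$ on an optimal tour, the modified instance has optimum at least $\OPT$. So the best of these forests has weight at least $\frac56\OPT$, and we complete it to a tour.
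\end{proof}

\section{An Extension to Weighted Path Covers}

\begin{proof}[Proof of Corollary~\ref{cover}]
Add one new vertex, and complete the graph with edges of weight $0$. Every set of disjoint paths in the original graph extends to a tour of at least the same weight. Conversely, deleting the added edges from a tour leaves disjoint paths of the same weight. So the two optima are equal, and Theorem~\ref{main} applies.
\end{proof}

\section{Appendix A: Two Linear Forests}

We prove Lemma~\ref{two} by induction on the number of vertices. The colors are $\alpha$ and $\beta$, and a vertex that is not heavy is \emph{light}. We use three operations, each of which preserves the hypotheses.
\begin{itemize}
\item To \emph{drop} a stub, delete it and leave its mate, if any, untied. Afterwards it can be colored consistently with its tie.
\item To \emph{cancel} two stubs, delete both. If both have mates outside the pair, tie those mates together. Afterwards the two stubs can be given different colors, consistently with their ties.
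\item To \emph{cut off} a vertex set, delete it and turn each leaving edge into a stub at its outer end. The edge later takes the color of that stub. We may tie pairs of the new stubs, and we then say that we tie the edges.
\end{itemize}
The two copies of a double edge always receive different colors. We apply the first of the following reductions that is available, color the smaller system, and extend the coloring.

\subsection{A vertex has at most two edges}

Let $x$ have at most two edges, and suppose first that it does not have exactly one edge and three stubs. Cancel its stubs in pairs, and drop any that is left over. Cut off $x$, tying its edges if there are two. No color appears three times at $x$, and no monochromatic cycle passes through $x$.

If there is no such vertex, every light vertex has three edges and no stub. Suppose that $x$ has one edge $xy$ and three stubs. Then $y$ is light. Cancel two stubs of $x$ and drop the third. Cut off $\{x,y\}$ and tie the other two edges of $y$. Color $xy$ differently from the dropped stub.

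From now on, each heavy vertex has at most one stub.

\subsection{A path of double edges has light ends}

Suppose that two light vertices are joined by a double edge, or that a heavy vertex has two double edges. By the hypotheses, exactly two edges leave this path of double edges. Cut off the path and tie those two edges.

Assume now that neither configuration occurs. If there is no heavy vertex, create one by adding an untied stub. Fix a heavy vertex $v$. All of its neighbors are light.

\subsection{The vertex $v$ lies in a triangle}

Suppose first that some triangle $vxy$ has $vx$ double. Let $f$ be the remaining edge or stub at $v$, and let $g$ be the remaining edge at $y$. Drop $f$ if it is a stub. Cut off the triangle, tying $f$ and $g$ if $f$ is an edge. Color $xy$ like $f$, and give $vy$ the other color. No monochromatic cycle lies in the triangle or passes through it.

Otherwise take a triangle $vxy$. All three of its sides are single. Let $g_x,g_y$ be the third edges at $x,y$, and let $f_1,f_2$ be the remaining edges or stubs at $v$. We will tie $g_x$ and $g_y$. There are then two ways to color the triangle.
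\begin{itemize}
\item[(a)] If $f_1$ and $f_2$ both have color $\alpha$, give $vx,vy$ color $\beta$ and give $xy$ color $\alpha$. A monochromatic cycle can then meet the triangle only by using $f_1$ and $f_2$.
\item[(b)] If $f_1$ and $f_2$ differ, choose either color as the \emph{through color}, say $\alpha$. By symmetry, let $g_x$ have color $\alpha$. Give $vx$ color $\beta$, and give $vy,xy$ color $\alpha$. A monochromatic cycle meeting the triangle must then have the through color and use $f_1$ or $f_2$.
\end{itemize}

If $f_1$ is a stub, drop it and cut off the triangle. Use (a), or use (b) with the color of $f_1$ as the through color.

If $f_1,f_2$ form a double edge $vz$, then the third edge $e$ of $z$ does not go to $x$ or $y$. Cut off $\{v,x,y,z\}$, and use (b) with a through color different from the color of $e$.

Finally, let $f_1=vz$ and $f_2=vz'$ with $z\ne z'$. Delete $v$, add an edge $zz'$, and cut off $\{x,y\}$. The new edge joins light vertices that were joined at most once. It creates no triple edge and no vertex with two double edges, so the hypotheses still hold. Give $f_1$ and $f_2$ the color of the new edge, and use (a).

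\subsection{The vertex $v$ lies in no triangle}

To \emph{release} a neighbor $x$ joined to $v$ by a single edge, we include $x$ in the set that is cut off and tie its other two edges. The edge $vx$ can then take either color without violating the degree condition at $x$. Any monochromatic cycle through $x$ uses $vx$.

Suppose that $v$ has a double edge $vz$, and let $e$ be the third edge of $z$. Cut off $v$, $z$ and the other neighbors of $v$, releasing the latter. If $v$ has a stub, let the new stub of $e$ inherit its tie. We may assume that $e$ receives color $\alpha$. No $\beta$-cycle can then pass through $v$, because its $\beta$-path ends at $z$.

If $v$ has a stub, give it color $\alpha$ and give the single edge at $v$ color $\beta$. Otherwise $v$ has two released neighbors. The $\alpha$-path that leaves $z$ along $e$ ends at no more than one of them. Give color $\alpha$ to the edge from $v$ to a released neighbor where it does not end, and give $\beta$ to the last edge.

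Suppose that $v$ has no double edge. Cut off $v$ and three neighbors $x_1,x_2,x_3$, releasing all three. Let $f$ be the fourth edge or stub at $v$, dropped if it is a stub. We may assume that $f$ receives color $\alpha$. We give one edge $vx_i$ color $\alpha$ and the other two color $\beta$. At most one choice of $i$ closes an $\alpha$-cycle through $f$. At most one choice closes a $\beta$-cycle, since at most one pair of the $x_i$ are the ends of a common $\beta$-path. So some choice is good. This proves Lemma~\ref{two}.\qed

\section{Appendix B: The Hamiltonian Case}

We prove Lemma~\ref{ham}. A sparse $5$-regular multigraph has at least six vertices. Let $Z$ be the given Hamiltonian cycle and let $Q=G-E(Z)$. Then $Q$ is cubic and has no triple edge. Call an edge of $Z$ \emph{loose} if it is not a copy of a triple edge of $G$. Every vertex meets a loose edge.

If $Q+e$ has a good coloring for some $e\in E(Z)$, then $Z-e$ serves as the third color. Suppose, for a contradiction, that no such $e$ exists.

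First, $Q$ is connected. Otherwise some $e\in E(Z)$ joins two components of $Q$. Color $Q$ by Lemma~\ref{two}. After swapping the colors in one component if necessary, the same color appears only once at each end of $e$, and we can give that color to $e$.

Partition the vertices into \emph{cells}. The two ends of a double edge of $Q$ form a cell, and every other vertex is a cell by itself. Let $uv$ be loose. A single edge $ux$ of $Q$ is an \emph{exit} for $uv$ if the cell of $x$ does not contain $v$ and no edge of $Q$ other than $ux$ joins that cell to $\{u,v\}$.

\subsection{There is an exit}

In $Q+uv$, cut off the cell of $x$ together with its neighbors other than $u$, and drop the stub of $ux$. Only $v$ remains heavy, so Lemma~\ref{two} applies, with the ties specified below. Afterwards, give $ux$ a color that appears only once at $u$, say $\alpha$.

Suppose that the cell is $\{x,x'\}$, and let $z$ be the other neighbor of $x'$. Tie the two remaining edges of $z$. Give $x'z$ color $\beta$.

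Otherwise $x$ has two further neighbors $x_1,x_2$.
\begin{itemize}
\item If they are not adjacent, tie the two remaining edges at each. Give $xx_1$ and $xx_2$ different colors. At most one of the two ways to do so closes an $\alpha$-cycle through $ux$.
\item If they are joined by a single edge, tie their two third edges. Say that the one at $x_1$ has color $\alpha$. Give $xx_2$ color $\alpha$, and give $xx_1,x_1x_2$ color $\beta$.
\item If they are joined by a double edge, give $xx_1$ and $xx_2$ different colors.
\end{itemize}
Each case gives a good coloring of $Q+uv$. So there are no exits.

\subsection{There is no exit}

Suppose that $Q$ is simple. Then every edge of $Z$ is loose. If $u$ is adjacent to $x$ in $Q$, then each $Z$-neighbor of $u$ either equals $x$ or is adjacent to $x$ in $Q$. Following $Z$ from $u$ in both directions shows that $x$ is adjacent to all other vertices. This is impossible, as $Q$ is cubic and has at least six vertices. So $Q$ has a double edge.

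We claim that no double edge $xy$ of $Q$ lies in a triangle $xys$ of $Q$. Otherwise let $s'$ be the third neighbor of $s$, and let $xv$ be loose. Since $xs$ is not an exit, $v\in\{s,y,s'\}$. If $v=y$, the edge is not loose. If $v=s$, the triangle has two multiple sides in $G$. So $v=s'$, and the other edge of $Z$ at $x$ must be a copy of $xy$. The same holds at $y$. Hence $Z$ contains the triangle $xys'$, which is impossible. This proves the claim.

For a vertex $p$ on a double edge of $Q$, write $p'$ for its other neighbor in $Q$. Let $xy$ be a double edge and let $xv$ be loose. Consider the single edges of $Q$ at $v$. None is an exit, so by the claim each one goes to $x$, to $y$, or to the cell of $x'$. At most one goes to the cell of $x'$, and none does if $v=x'$. So $v$ has at most two single edges. It therefore has a double edge $vz$ and one single edge $vv'$.

By symmetry, $x'$ is $v$, is $z$, or lies in the cell of $v'$. If $v'=y$ or $x'=z$, these conditions make $\{x,y,v,z\}$ a component of $Q$, which is impossible. Two possibilities remain:
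\begin{itemize}
\item $xx'$ and $vv'$ are the same edge. In this case put $X=\emptyset$.
\item $x'$ and $v'$ lie in one cell $X$ outside $\{x,y,v,z\}$. If $|X|=1$, let $g$ be its third edge. By the claim, $g$ goes to neither $y$ nor $z$.
\end{itemize}

Suppose that $y$ and $z$ are not adjacent in $Q$. In $Q+xv$, cut off $\{x,y,v,z\}\cup X$, tie $yy'$ and $zz'$, and apply Lemma~\ref{two}. Let $\alpha$ be the color of $g$ if $g$ exists, and either color otherwise. Give the loose edge $xv$ color $\alpha$, and give $xx'$ and $vv'$ color $\beta$. In each color, the only path through the removed set runs from $y$ to $z$. The edges $yy'$ and $zz'$ have different colors, so the coloring is good, a contradiction.

Hence $yz$ is an edge of $Q$, and $X\ne\emptyset$ because $Q$ is connected. These conclusions hold for every loose edge at an end of a double edge. Apply them to a loose edge at $y$. The cell of $y'=z$ is $\{z,v\}$, so this loose edge goes to $v'$, and $v'$ lies on a double edge. Thus $X=\{x',v'\}$, and $Q$ is the hexagon $xyzvv'x'$ with alternate edges doubled.

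Every vertex now lies on a double edge, so every loose edge joins opposite vertices of the hexagon. Each vertex therefore meets exactly one loose edge, and its other edge in $Z$ is a copy of a triple edge. This says that $G=K^*$, a contradiction. This proves Lemma~\ref{ham}.\qed

\end{document}
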